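# The kink of the $\phi^4_{1+1}$ quantum field theory is a relativistic particle with the Dashen–Hasslacher–Neveu mass

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the soliton sector of the double-well $\phi^4_{1+1}$ theory, defined by antiperiodic boundary conditions, in the infinite-volume limit at fixed small coupling $g$ and with no ultraviolet cutoff. We prove that, up to just below the classical kink–meson threshold, the energy–momentum spectrum consists of exactly two isolated, nondegenerate relativistic mass shells: the kink and its excited state. The kink mass has an asymptotic expansion to all orders in $g^2$, beginning with the Dashen–Hasslacher–Neveu formula. The same mass gives the sharp asymptotics of the tunnelling splitting between the two vacua.

## 1. Introduction

We use the normalization of Stuart [St], with $m=1$. The potential is
$$U(\phi)=\frac{(1-g^2\phi^2)^2}{2g^2}.$$
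The mesons have classical mass $2$, and the kink $g^{-1}\tanh x$ has energy $M_0=4/(3g^2)$. In 1974 Dashen, Hasslacher and Neveu [DHN] predicted that the quantum theory contains a particle of mass
$$M_0+\mu_0+O(g^2),\qquad \mu_0=\frac1{2\sqrt3}-\frac3\pi,$$
and an excited state heavier by about $\sqrt3$. We prove these predictions.

Let $\mathcal H_L^\pm$ be the Fock space of the free field of mass 2 with $\phi(x+L)=\pm\phi(x)$. Let $H_0$ be the free Hamiltonian, $P$ the momentum, and $\Theta$ the symmetry $\phi\mapsto-\phi$. With $\mathcal V(\phi)=U(\phi)-2\phi^2$, put
$$H_L^\pm=H_0+\int_0^L{:}\mathcal V(\phi(x)){:}\,dx-\frac2\pi\sum_{n\ge1}(\pm1)^n\frac{K_1(2nL)}n .$$
Wick ordering is always relative to the mass 2 field on the infinite line, so both sectors have the same counterterms. The last term is the free Casimir energy, which is $O(e^{-2L})$; $K_1$ is the modified Bessel function.

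Let $E(L)$ be the ground state energy of $H_L^+$, and $E(L)+\Delta(L)$ its lowest $\Theta$-odd eigenvalue. The soliton sector is $\mathcal H_L^-$, where $P$ has spectrum $\frac\pi L\mathbb Z$. Let
$$\mathcal E_0(L,p)\le\mathcal E_1(L,p)\le\cdots$$
be the eigenvalues of $H_L^--E(L)$ on $\{P=p\}$, repeated according to multiplicity. Write $a\wedge b=\min(a,b)$.

**Theorem 1.** Let $0<\varepsilon<1/10$. For every sufficiently small $g>0$ there are numbers $M<M^*$ with the following properties.

**(A) Mass shells.** Put $\tau=M+2-\varepsilon$. As $L\to\infty$ with $g$ fixed, uniformly in $p\in\frac\pi L\mathbb Z$,
$$\mathcal E_0(L,p)\wedge\tau=\sqrt{M^2+p^2}\wedge\tau+o(1),\qquad \mathcal E_1(L,p)\wedge\tau=\sqrt{M^{*2}+p^2}\wedge\tau+o(1).$$
Moreover $\mathcal E_2(L,p)\ge\tau$ for all $p$ once $L$ is large.

**(B) Masses.** As $g\to0$, $M^*-M\to\sqrt3$. There are constants $\mu_1,\mu_2,\dots$ such that, for every $n\ge0$,
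$$M=\frac4{3g^2}+\frac1{2\sqrt3}-\frac3\pi+\sum_{j=1}^n\mu_jg^{2j}+O(g^{2n+2}).$$

**(C) Tunnelling.** Uniformly in $g$ and in $L\ge\log^2(1/g)$,
$$\Delta(L)=\frac{2M}\pi K_1(ML)\,\bigl(1+O(e^{-L})\bigr).$$

The antiperiodic definition of the soliton sector is a standard nonperturbative one (see for example [RW]), and it preserves translation invariance. We do not address its unitary equivalence, in the limit, with the algebraic soliton representation of [F].

### Previous results

Glimm, Jaffe and Spencer [GJS] constructed the two pure phases and proved their mass gap. Fröhlich [F] constructed soliton sectors. Bellissard, Fröhlich and Gidas [BFG] bounded the soliton mass below by a surface tension and showed that it has order $g^{-2}$. One-soliton particle states were obtained in lattice models by cluster expansions [FM, Ma].

Stuart [St] derived $\mu_0$ rigorously for the quadratic Hamiltonian and showed that it appears in the $g\to0$ dynamics with a spatial cutoff. Other rigorous semiclassical results keep the spatial cutoff [A] or the torus [GST] fixed. A formal one-loop computation of $\Delta(L)$ is in [RV].

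To our knowledge, neither an isolated kink mass shell nor the one-loop term of the true mass had been established for the continuum model in infinite volume.

### Method

A torus partition function is a trace in many ways, one for each choice of a closed geodesic as space. Comparing two such traces gives a quadratically convergent induction on scales. This idea comes from the recent proof of the spin-one Haldane gap [O]; see [X1, X2] for accounts and extensions. Section 5 adapts it to the two vacua.

The kink needs more, because its contribution is exponentially small and its gap exists only at fixed momentum. We use sheared tori to express the fixed-momentum trace through an Abel transform of $\Delta$ that does not depend on $L$ (Section 6). This gives a second induction, which produces both masses (Section 7). The inputs are Laplace asymptotics on tori of size polylogarithmic in $1/g$ (Section 3) and an Agmon estimate (Section 4).

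**Conventions.** Fix $2-\varepsilon<\beta<\gamma<2$ and put $\lambda=\log(1/g)$. The coupling $g$ is always sufficiently small. Constants $c,C$ and implied constants may depend on $\varepsilon,\beta,\gamma$ and on fixed exponents, but not on $g$ or on the lengths.

## 2. Preliminaries

### Tori

Let $\mathcal C=(-\nabla^2+4)^{-1}$ on $\mathbb R^2$. Let $\Gamma$ be a lattice of covolume $|\Gamma|$ and $\chi:\Gamma\to\{\pm1\}$ a character. Let $\mathbb E$ be expectation for the Gaussian field with covariance $\sum_{\nu\in\Gamma}\chi(\nu)\mathcal C(z-z'+\nu)$. Put
$$V=\int_{\mathbb R^2/\Gamma}{:}\mathcal V(\phi){:},\qquad Z(\Gamma,\chi)=Z_0\,\mathbb Ee^{-V},\qquad \log Z_0=|\Gamma|\sum_{\nu\ne0}\chi(\nu)\frac{K_1(2|\nu|)}{\pi|\nu|}.$$
Then $Z(\Gamma,\chi)$ is invariant under rotations and reflections.

We use the following standard finite-volume facts [S1, GJ, HK], whose proofs are the same for either sign. The $H_L^\pm$ are self-adjoint and bounded below. Their semigroups are trace class and are norm limits of the ultraviolet-cutoff semigroups. The ground state of $H_L^+$ is simple and even. Finally, if $\Gamma$ has basis $(L,0),(a,T)$, on which $\chi$ takes the values $\pm1$ and $(-1)^j$, the Feynman–Kac formula gives
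$$Z(\Gamma,\chi)=\operatorname{Tr}\bigl(\Theta^je^{-TH_L^\pm+iaP}\bigr).\tag{2.1}$$
To check the factor $Z_0$, expand the logarithm of the free trace and apply Poisson summation, using
$$\frac1{2\pi}\int e^{-t\sqrt{m^2+k^2}+ikx}dk=\frac{mt}{\pi r}K_1(mr),\qquad r=\sqrt{t^2+x^2}.\tag{2.2}$$
The Casimir energy supplies the terms $\nu=(nL,0)$.

For rectangular tori we write
$$Z(L,T)=\operatorname{Tr}e^{-TH_L^+}=Z(T,L),\qquad Y(L,T)=\operatorname{Tr}e^{-TH_L^-}=\operatorname{Tr}\bigl(\Theta e^{-LH_T^+}\bigr).$$
The first expression for $Y$ gives
$$Y(L,T')\le Y(L,T)^{T'/T}\qquad(T'\ge T).\tag{2.3}$$

### An ultraviolet cutoff

On the $L\times T$ torus with coordinates $(x,t)$, let $\phi_N$ be the projection of $\phi$ onto $t$-frequencies $|k|\le N$. Put
$$V_N=\int{:}\mathcal V(\phi_N){:},\qquad\text{with Wick constant}\quad c_N=\frac1{4\pi}\int_{-N}^N\frac{dk}{\sqrt{k^2+4}}.$$

**Lemma 2.** Let $L,T\ge1$, $N\ge(LT/g)^{100}$ and $q\in\{1,2\}$. For either boundary condition in $x$,
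$$e^{-qV}=e^{-qV_N}\bigl(1+O(N^{-1/8})\bigr)+\rho,\qquad \mathbb E|\rho|\le e^{-(LT/g)^5}.$$

*Proof.* This is Nelson's argument. By Hausdorff–Young, the covariances of $\phi$ and $\phi_N$ differ by $O(N^{-1/2})$ in $L^4$. Hence $\|V-V_N\|_{2}\le CLTN^{-1/4}$. Also $V_N\ge-CLT(g^{-2}+\log^2N)$ pointwise.

Put $N_j=2^jN$. By hypercontractivity,
$$\mathbb P\bigl(|V-V_{N_j}|>N^{-1/8}\bigr)\le C\exp\bigl(-cN_j^{1/16}(LT)^{-1/2}\bigr).$$
If this event occurs for $j=0$, there is almost surely a last $j$ for which it occurs, and then $V\ge V_{N_{j+1}}-1$. So the exceptional set contributes at most
$$\sum_jC\exp\bigl(CLT(g^{-2}+\log^2N_j)-cN_j^{1/16}(LT)^{-1/2}\bigr)\le e^{-N^{1/20}}.\qquad\square$$

Taking $T=1$, $q=2$ and $N=(L/g)^{100}$ gives $\operatorname{Tr}e^{-(2H_L^--H_0)}\le e^{(L/g)^3}$. Therefore
$$H_L^-\ge\tfrac12H_0-(L/g)^3.\tag{2.4}$$

### Power sums

**Lemma 3.** Let $x_0\ge x_1\ge\dots\ge0$ and $\Sigma_t=\sum x_i^t$.

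(a) If $y,\delta>0$, $\Sigma_1=y+O(\delta)$ and $\Sigma_2=y^2+O(\delta y)$, then $x_0=y+O(\delta)$ and $\sum_{i\ge1}x_i=O(\delta)$.

(b) Let $y_0\ge y_1>0$, with $y_1\le1$ or $y_1^4\le y_0$. If $\Sigma_t=y_0^t+y_1^t+O(1)$ for $t=1,2,4$, then $\sum_{i\ge2}x_i=O(1)$ and $x_j^2=y_j^2+O(1)$ for $j=0,1$.

*Proof.* (a) This is trivial if $y=O(\delta)$. Otherwise use $\Sigma_2/\Sigma_1\le x_0\le\Sigma_1$.

(b) We may assume $y_0\ge1$. Let $\delta=\max(y_1,1)$, so that $\delta^4\le y_0$. By (a), $\sum_{i\ge1}x_i=O(\delta)$. The case $t=4$ gives $x_0^4=y_0^4+O(y_0)$, so $x_0^t=y_0^t+O(1)$ for $t=1,2$. Thus $\sum_{i\ge1}x_i^t=y_1^t+O(1)$ for $t=1,2$. If $y_1\le1$ we are done. Otherwise apply (a) to $(x_i)_{i\ge1}$ with $\delta=1$. $\square$

## 3. Laplace asymptotics on small tori

**Proposition 4.** Fix $A\ge200$ and let $2\le L,T\le\lambda^A$.

(a) $Z(L,T)=2Z_0(1+O(g))$.

(b) If also $L\ge\lambda^2$, then
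$$\frac{2Y(L,T)}{LZ(L,T)}=\sqrt{\frac{2M_0}{\pi T}}\;e^{-(M_0+\mu_0)T}\bigl(1+e^{-\sqrt3T}+O(e^{-\gamma T})\bigr)\bigl(1+O(g)\bigr).$$

(c) Fix $n$. Let $g^{-200}\le N\le g^{-A}$ and $N^{-1/8}\le g^{2n+1}$. Then the last factor in (b) can be replaced by $1+\sum_{j=1}^nb_jg^{2j}+O(g^{2n+1})$, where $b_j$ depends only on $L,T,N$ and $|b_j|\le\lambda^C$.

*Proof.* For (a) and (b), take $N=g^{-200}$. By Lemma 2 it suffices to treat $V_N$, and we write $\phi$ for $\phi_N$. The letter $\Lambda$ denotes a fixed power of $\lambda$ that may change from line to line. Distances are in $L^2$ of the torus.

**Step 1: the classical problem.** Let $S(u)=\frac12\int|\nabla u|^2+(1-u^2)^2$. In the periodic case put $u_*=1$.

In the antiperiodic case let $u_*(x)$ solve $u''=2u(u^2-1)$, with $u(0)=0<u'(0)$ and $u'^2=(1-u^2)^2-\delta^2$. Its quarter period is
$$\int_0^{\sqrt{1-\delta}}\bigl((1-u^2)^2-\delta^2\bigr)^{-1/2}du=\tfrac12\log(1/\delta)+O(1).$$
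Choose $\delta\asymp e^{-L}$ so that this equals $L/2$. Then $u_*$ is odd and antiperiodic, and it is positive and concave on $(0,L)$. On $[0,L/2]$ we have $1-u_*^2-\delta\le u_*'\le1-u_*^2$, and hence
$$0\le\tanh x-u_*(x)\le CLe^{-L}.\tag{3.1}$$
Consequently $S(u_*)$ and $\|\partial_xu_*\|_2^2$ both equal $\frac43T+O(g^\infty)$.

Let $\Phi=u_*/g$. Let $\mathcal O$ be $\{\pm\Phi\}$ in the periodic case and the set of $x$-translates of $\Phi$ in the antiperiodic case. We claim that
$$\operatorname{dist}(u,g\mathcal O)^2\le C(L^2+T^2)\bigl(S(u)-S(u_*)\bigr).\tag{3.2}$$

First let $u$ depend only on $x$. In the antiperiodic case translate it so that $u(0)=u(L)=0$. Substitute $u=u_*\eta$, as in [LM]. After an integration by parts, the excess of the one-dimensional energy over that of $u_*$ is
$$\mathcal X=\frac12\int_0^Lu_*^2\eta'^2+u_*^4(1-\eta^2)^2.$$
The boundary terms vanish because $u(x)^2=o(x)$ near $0$, and similarly near $L$. For some $x_0\in[1,2]$ and some sign, $|\eta(x_0)\mp1|^2\le C\mathcal X$. By concavity, $u_*(x)\le Cu_*(y)$ for $y$ between $x$ and $x_0$. Therefore $u_*(x)|\eta(x)-\eta(x_0)|\le C\sqrt{L\mathcal X}$, and so $\int_0^L(u\mp u_*)^2\le CL^2\mathcal X$.

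For general $u$ we have $S(u)-S(u_*)=\int\mathcal X(t)\,dt+\frac12\|\partial_tu\|_2^2$. Choose $t_0$ where $\mathcal X$ is at most its average. Then (3.2) follows from $\int|u(x,t)-u(x,t_0)|^2dx\le T\|\partial_tu\|_2^2$.

**Step 2: localization.** Put $v_L=6(1-u_*^2)$ and
$$\mathcal R(\varphi)=-\tfrac12v_L\varphi^2+2gu_*\varphi^3+\tfrac12g^2\varphi^4,\qquad W=\int{:}\mathcal R(\varphi){:}.$$
The Cameron–Martin formula gives
$$\mathbb E\bigl[\mathcal F(\phi)e^{-V_N}\bigr]=e^{-S(u_*)/g^2}\,\mathbb E\bigl[\mathcal F(\Phi+\varphi)e^{-W}\bigr].$$
For $R_1\ge1$ let $\mathcal U(R_1)=\{\|\varphi\|_2\le\operatorname{dist}(\Phi+\varphi,\mathcal O)+R_1\}$. We claim that, for all $R_2\ge0$,
$$\mathbb E\bigl[e^{-W};\ \mathcal U(R_1),\ \|\varphi\|_\infty>R_2\bigr]\le\exp\bigl(\Lambda+R_1^2-R_2^2/\Lambda\bigr).\tag{3.3}$$

The field has variance $O(\lambda)$, and $\mathbb E|\varphi(z)-\varphi(z')|^2\le CN^2|z-z'|$. By Dudley's bound, the set $\mathcal B=\{\|y\|_\infty\le C\lambda\}$ has probability at least $1/2$. Let $d(\varphi)$ be the distance to $\mathcal B$ in the Cameron–Martin norm $\|h\|_{H^1}^2=\int|\nabla h|^2+4h^2$. Borell's inequality [Bo] gives $\mathbb P(d>s)\le e^{-s^2/2}$. Write $\varphi=y+h$ with $y\in\mathcal B$ and $\|h\|_{H^1}=d$. Because of the cutoff, $\|\varphi\|_\infty\le\Lambda(1+d)$.

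Put
$$I=\tfrac12d^2+\int\mathcal R(h)=g^{-2}\bigl(S(u_*+gh)-S(u_*)\bigr),\qquad B^2=d^2+g^2\|h\|_4^4.$$
On $\mathcal U(R_1)$ we have $\|h\|_2\le\operatorname{dist}(\Phi+h,\mathcal O)+2\|y\|_2+R_1$. By (3.2), $\|h\|_2^2\le\Lambda(I+R_1^2)$. Since $\mathcal R(h)\ge\frac14g^2h^4-Ch^2$, it follows that $B^2\le\Lambda(I+R_1^2)$.

Expanding the polynomial and using $\int g^2|h|^3\le g^2\|h\|_2\|h\|_4^2\le gB^2$, we get
$$\Bigl|W-\int\mathcal R(h)\Bigr|\le\Lambda\int\bigl(1+|h|+gh^2+g^2|h|^3\bigr)\le\Lambda(1+B+gB^2).$$
Hence $W+\frac12d^2\ge B^2/\Lambda-R_1^2-\Lambda\ge d^2/\Lambda-R_1^2-\Lambda$. Integrating against the tail bound for $d$ proves (3.3).

**Step 3: the collective coordinate** (antiperiodic case). Put
$$R=g^{-1/20},\qquad J=\|\Phi'\|_2,\qquad\zeta=\Phi'/J,\qquad \phi^s(x,t)=\phi(x+s,t),$$
where $s\in\mathbb R/2L\mathbb Z$. The function $\xi(s)=\langle\phi^s,\zeta\rangle$ satisfies $\xi'(s)=J-\langle\phi^s-\Phi,\zeta'\rangle$, and $\|\zeta'\|_2\le C$.

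We have $\|\Phi^s-\Phi\|_2\ge cJ\min(|s|,1)$ for $|s|\le L$. So the set $\mathcal I=\{s:\|\phi^s-\Phi\|_2\le R\}$ lies in an arc of length $CR/J$, on which $\xi'=J+O(R)>0$. Thus
$$\int_{\mathcal I}e^{-\xi^2/2}\xi'\,ds\le\sqrt{2\pi}.$$
If $\operatorname{dist}(\phi,\mathcal O)\le R/2$, then $\xi$ vanishes at a minimizing $s$, and $\xi(\mathcal I)\supset[-R/4,R/4]$. The integral is then $\sqrt{2\pi}+O(g^\infty)$.

The set $\{\operatorname{dist}(\phi,\mathcal O)>R/2\}$ is covered by at most $2LJ+1$ translates of $\Phi+(\mathcal U(1)\cap\{\|\varphi\|_2>R/2\})$, and (3.3) applies to each. We also apply (3.3) with $R_1=R$ and $R_2=R^2$. Let $\mathcal G=\{\|\varphi\|_2\le R,\ \|\varphi\|_\infty\le R^2\}$. By translation invariance, up to a factor $1+O(g^\infty)$,
$$\mathbb Ee^{-V_N}=\frac{2LJ}{\sqrt{2\pi}}e^{-M_0T}\Bigl\{\mathbb E\Bigl[e^{-W-\frac12\langle\varphi,\zeta\rangle^2}\bigl(1-J^{-1}\langle\varphi,\zeta'\rangle\bigr);\mathcal G\Bigr]+O(e^{-R})\Bigr\}.\tag{3.4}$$
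In the periodic case (3.3) gives directly $\mathbb Ee^{-V_N}=2\mathbb E[e^{-W};\mathcal G]+O(e^{-R})$.

**Step 4: the determinant.** Let $D_L(z)=\det(1-v_L(-\partial_x^2+4+z)^{-1})$ on the antiperiodic interval $[-L/2,L/2]$. Let $D(z)$ be the same determinant on $\mathbb R$, with $v=6\operatorname{sech}^2x$. This is the inverse transmission coefficient [S2], so the Jost solutions of [St, Appendix A] give
$$D(z)=\frac{(\omega-1)(\omega-2)}{(\omega+1)(\omega+2)},\qquad\omega=\sqrt{4+z}.$$

For $z\ge0$ or $|z|\le1$ we have $D_L=D+O(e^{-L/3})$. To see this, write the antiperiodic resolvent kernel as $\sum_n(-1)^ne^{-\omega|x-y+nL|}/2\omega$. By (3.1), $v_L\le CLe^{-2|x|}$. Between two factors $v_L^{1/2}$, the terms $n\ne0$ have rank one and total trace norm at most $CL^2e^{-L}$. Replacing $v_L$ by $v$ in the term $n=0$ costs $C\|v_L-v\|_{L^1}^{1/2}$ in trace norm. Fredholm determinants are locally Lipschitz in that norm.

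The operator $-\partial_x^2+4-v_L$ is nonnegative by (3.2) and annihilates $u_*'$. By Rouché's theorem, $0$ is its only eigenvalue in $[0,1]$, and it is simple. Hence
$$\mathcal A:=-\nabla^2+4-v_L+|\zeta\rangle\langle\zeta|\ \ge\ cT^{-2}(-\nabla^2+4).\tag{3.5}$$

Let $\mathcal N=\mathbb E\exp\bigl(\frac12\int v_L{:}\varphi^2{:}-\frac12\langle\varphi,\zeta\rangle^2\bigr)$. Decompose in $t$-frequencies $k\in\frac{2\pi}T\mathbb Z$ and use $\int v=12$. Since $L\ge\lambda^2$,
$$\mathcal N^{-1}=e^{6Tc_N}D'(0)^{1/2}\prod_{0<|k|\le N}D(k^2)^{1/2}\,\bigl(1+O(g^\infty)\bigr).$$
Write
$$D(k^2)=\frac{k^2}{k^2+4}\cdot\frac{k^2+3}{k^2+4}\,e^{-2\psi(k)},\qquad\psi=\log(1+1/\omega)+\log(1+2/\omega).$$
By the product formula for $\sinh$, the rational factors contribute
$$\frac{T\sinh(\sqrt3T/2)}{2\sinh^2T}\,\bigl(1+O(T/N)\bigr).$$
The function $\psi$ is analytic for $|\operatorname{Im}k|<2$, with $\psi'=O(|k|^{-2})$ at infinity. Poisson summation therefore gives
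$$6Tc_N-\sum_{|k|\le N}\psi(k)=T\bigl(j(1)+j(2)\bigr)+O(e^{-\gamma T}+T/N),$$
where
$$j(a)=\frac1{2\pi}\int_{\mathbb R}\Bigl[\frac a\omega-\log\Bigl(1+\frac a\omega\Bigr)\Bigr]dk.$$
For $a=2\cos\vartheta$, the substitution $k=2\sinh s$ gives $j'(a)=\vartheta\cot\vartheta/\pi$. So $j(a)=1-\frac2\pi(\vartheta\sin\vartheta+\cos\vartheta)$, and $j(1)+j(2)=2-\frac1{\sqrt3}-\frac3\pi$. Since $\frac{\sqrt3}2-2+j(1)+j(2)=\mu_0$,
$$\mathcal N=T^{-1}e^{-\mu_0T}\bigl(1+e^{-\sqrt3T}+O(e^{-\gamma T})\bigr)\bigl(1+O(T/N)\bigr).\tag{3.6}$$

**Step 5: expansion.** Let $W'$ be the cubic and quartic part of $W$. The expectation in (3.4) equals
$$\mathcal N\,\mathbb E_{\mathcal A}\bigl[e^{-W'}(1-J^{-1}\langle\varphi,\zeta'\rangle);\mathcal G\bigr],$$
where $\mathbb E_{\mathcal A}$ has covariance $\mathcal A^{-1}$ on the cutoff modes. By (3.5) and Gaussian comparison, $\mathbb P_{\mathcal A}(\|\varphi\|_\infty>s)\le2e^{-s^2/\Lambda}$.

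On $\mathcal G$ we have $|W'|\le\Lambda gR^6\le g^{1/2}$. Expand $e^{-W'}$ to order $4n+2$, and then remove the restriction to $\mathcal G$ at cost $O(g^\infty)$. As $J^{-1}=g/\|\partial_xu_*\|_2$, the result is a polynomial in $g$ with constant term 1. Its coefficients depend only on $L,T,N$ and are bounded by $\Lambda$. It is even, by the symmetry $(g,\varphi)\mapsto(-g,-\varphi)$.

The periodic case is the same with $\mathcal N=1$, which proves (a). For (b) and (c), combine (3.4) and (3.6). Here $J=\sqrt{M_0T}\,(1+O(g^\infty))$, and the two factors $Z_0$ have ratio $1+O(g^\infty)$. $\square$

## 4. An Agmon estimate

Let $1\le T\le1/g$ and $N=g^{-200}$. Consider $H=H_T^+$ in the Schrödinger representation, with spatial coordinate $t\in[0,T]$. Put
$$u=g\phi_N,\qquad w(u)=\int_0^u(1-y^2)_+dy,\qquad F=g^{-2}\int_0^Tw(u)\,dt.$$
Then $|F|\le\frac12M_0T$. The set $\{F=0\}$ is null, because it meets each line in the direction of the constant function exactly once. Let $\Pi_\pm$ be the indicators of $\{\pm F>0\}$ and put $\sigma=\Pi_+-\Pi_-$. The involution $\sigma$ commutes with $P$ and anticommutes with $\Theta$.

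**Lemma 5.** Let $s\ge1$, $K=e^{-2sH}$ and $\theta(s)=\tanh(s/8T^2)$. In trace norm,
$$\|K\Pi_-K\Pi_+K\|_1\le\exp\bigl(-\theta(s)M_0T+CT\lambda s\bigr).$$

*Proof.* Let $\bar u$ be the mean of $u$, and put
$$G=\tfrac12M_0T-|F|,\qquad W_1=\frac1{2g^2}\int(1-u^2)_+^2,\qquad W_2=\frac1{g^2T^2}\int\min\bigl((u-\bar u)^2,1\bigr).$$
For the $L^2$ gradient in field space, $\frac12|\nabla G|^2=\frac12|\nabla F|^2\le W_1$ almost everywhere. Also
$$G\le8T^2(W_1+W_2).\tag{4.1}$$
Indeed, by symmetry assume $\bar u\ge0$, and use $G\le g^{-2}\int(\frac23-w(u))$. The integrand is at most $4(1-u^2)_+^2$ where $u\ge-\frac12$. Elsewhere it is at most $\frac43$, and there $|u-\bar u|\ge\frac12$.

Next we show that
$$\operatorname{Tr}e^{-(H-W_1-W_2)}\le e^{CT\lambda}.\tag{4.2}$$
Use the Feynman–Kac formula on the $1\times T$ torus. Since $W_1+W_2\le2T/g^2$, Lemma 2 lets us replace $V$ by $V_N$. Pointwise,
$${:}\mathcal V(\phi_N){:}-\frac{(1-u^2)_+^2}{2g^2}\ \ge\ \frac{(u^2-1)_+^2}{2g^2}-3c_Nu^2-2\phi_N^2\ \ge\ (g^2-2)\phi_N^2-C\lambda.$$
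Bound $W_2$ by $T^{-2}\int(\phi_N-\bar\phi_N)^2$, and note that $2T^{-2}\le k^2/2$ for nonzero frequencies $k$. The logarithm of the remaining Gaussian integral is at most
$$\sum_{q\in2\pi\mathbb Z}\ \sum_{|k|\le N}\log\Bigl(1+\frac{12}{q^2+k^2+g^2}\Bigr)\le CT\lambda.$$
This proves (4.2). In particular $H\ge W_1+W_2-CT\lambda$.

Now apply Davies' method [Da]. For $\Psi_s=e^{\theta(s)G}e^{-sH}\Psi$,
$$\frac12\frac d{ds}\|\Psi_s\|^2=-\bigl\langle\Psi_s,\bigl(H-\theta'G-\tfrac12\theta^2|\nabla G|^2\bigr)\Psi_s\bigr\rangle\le CT\lambda\|\Psi_s\|^2,$$
by (4.1) and $8T^2\theta'+\theta^2=1$. The same computation applies to a constant multiple of $F$. With $\theta=\theta(s)$ we obtain
$$\|e^{\theta G}e^{-sH}\|\le e^{CT\lambda s},\qquad\|e^{-\theta F}Ke^{\theta F}\|\le e^{CT\lambda s}.$$
To avoid domain questions, first cut off the interaction at a frequency $N'\ge N$. This gives a finite-dimensional Schrödinger operator plus free oscillators, and the weights are bounded and Lipschitz. Then let $N'\to\infty$.

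By (4.2), also $\|e^{\theta G}K\|_1\le e^{CT\lambda s}$. The lemma follows from the identity
$$K\Pi_-K\Pi_+K=e^{-\theta M_0T}(Ke^{\theta G})\,\Pi_-\,(e^{-\theta F}Ke^{\theta F})\,\Pi_+\,(e^{\theta G}K).\qquad\square$$

**Lemma 6.** Let $K=e^{-2s(H-E(T))}$, $\mathsf U=\Theta e^{iaP}$ and $\rho\in\{\frac12,2\}$. Suppose that the circle $|z|=\rho$ has distance at least $1/4$ from the spectrum of $K$. Let $Q=\mathbf 1(K<\rho)$. Then, for integers $n\ge3$,
$$|\operatorname{Tr}(\mathsf UQK^n)|\le C\rho^n\|K\Pi_-K\Pi_+K\|_1.$$

*Proof.* Call the last norm $\eta$. Both $K[\sigma,K]K$ and $K\sigma[\sigma,K]K$ have trace norm at most $4\eta$. Put $A=QK^{n-2}$. Since $\sigma$ anticommutes with $\mathsf U$,
$$2\operatorname{Tr}(\mathsf UKAK)=\operatorname{Tr}\bigl(\mathsf U\sigma[\sigma,KAK]\bigr)=\operatorname{Tr}\mathsf U\sigma\bigl([\sigma,K]AK+K[\sigma,A]K+KA[\sigma,K]\bigr).$$
By cyclicity and $[\sigma,K]\sigma=-\sigma[\sigma,K]$, the first and third terms are each bounded by $4\eta\|QK^{n-3}\|$. For the second term use
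$$K[\sigma,A]K=\frac1{2\pi i}\oint_{|z|=\rho}z^{n-2}(z-K)^{-1}K[\sigma,K]K(z-K)^{-1}dz.\qquad\square$$

Take $T=1$, $s=L/6$, $n=3$ and $\rho=2$. Then $Q=1$ and the normalization of $K$ cancels, so $Y(L,1)\le C\exp(-\theta(1)M_0+C\lambda L)$. By (2.3),
$$Y(L,T)\le e^{-cT/g^2}\qquad(6\le L\le1/g,\ T\ge1).\tag{4.3}$$

## 5. The vacuum sector

Let $Q_L$ project off the lowest even and the lowest odd state of $H_L^+$. Put $X(L,T)=\operatorname{Tr}Q_Le^{-T(H_L^+-E(L))}$. Then
$$\begin{aligned}e^{TE(L)}Z(L,T)&=1+e^{-T\Delta(L)}+X(L,T),\\ e^{TE(L)}Y(T,L)&=1-e^{-T\Delta(L)}+O(X(L,T)).\end{aligned}\tag{5.1}$$

**Proposition 7.** There is $\ell_*$ independent of $g$, and $f=f(g)\in[-1,1]$, such that for $L\ge\ell_*$ and $T\ge L/2$,
$$|E(L)-fL|+\Delta(L)\le e^{-\gamma L},\qquad X(L,T)\le e^{-\gamma T},\qquad e^{fLT}Y(L,T)\le e^{-T}.$$

*Proof.* Call a scale $\ell$ *$\delta$-good* if there is a number $\mathsf f$ such that, for all $L\in[\ell,4\ell]$ and $T\in\{\ell,2\ell\}$,
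$$|e^{\mathsf fLT}Z(L,T)-2|\le\delta,\qquad e^{\mathsf fL\ell}Y(L,\ell)\le\delta.$$
Suppose this holds with $\delta$ small. By (2.3), $e^{\mathsf fLT}Y(T,L)\le\delta^{L/\ell}$ for $L,T\in[\ell,4\ell]$. For $T\in\{\ell,2\ell\}$, the traces of $e^{-TH_L^+}$ over the even and odd subspaces are therefore
$$\tfrac12\bigl(Z(L,T)\pm Y(T,L)\bigr)=e^{-\mathsf fLT}(1+O(\delta)).$$
Apply Lemma 3(a) in each subspace. For $L\in[\ell,4\ell]$ and $T\ge\ell$ this gives the first two bounds in
$$\ell|E(L)-\mathsf fL|\le C\delta,\qquad X(L,T)\le(C\delta)^{T/\ell},\qquad L\Delta(L)\le(C\delta)^{L/\ell}.\tag{5.2}$$
The third follows from the second line of (5.1) with $T=L$.

Now let $L\in[2\ell,8\ell]$ and $T\in\{2\ell,4\ell\}$. Apply (5.1) and (5.2) to the circle of length $T$. We get
$$Z(L,T)=2e^{-LE(T)}(1+O(\delta^2)),\qquad Y(L,2\ell)=e^{-LE(2\ell)}O(\delta^2).$$
The identity $Z(2\ell,4\ell)=Z(4\ell,2\ell)$ gives $2\ell E(4\ell)=4\ell E(2\ell)+O(\delta^2)$. So the scale $2\ell$ is $C_1\delta^2$-good, with $\mathsf f=E(2\ell)/2\ell$. Here $C_1$ is an absolute constant, which we take larger than the constant in (5.2).

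By Proposition 4(a) and (4.3), any fixed large $\ell_0$ is $\delta_0$-good for small $g$, with $\mathsf f=0$ and $\delta_0=C\ell_0^2e^{-2\ell_0}$. Choose $\ell_0$ so that $C_1\delta_0\le e^{-\gamma\ell_0}$. Then $\ell_n=2^n\ell_0$ is $\delta_n$-good, with $C_1\delta_n=(C_1\delta_0)^{2^n}\le e^{-\gamma\ell_n}$. Taking $L\in[2\ell_n,4\ell_n]$ in (5.2) proves the bound on $X$, and also $L\Delta(L)\le e^{-\gamma L}$.

For $L\le T\le2L$, the identity $Z(L,T)=Z(T,L)$ now gives
$$|E(L)/L-E(T)/T|\le Ce^{-\gamma L}/L^2.$$
So $f=\lim E(L)/L$ exists and has the stated properties. Finally, (5.1) gives $e^{fL^2/2}Y(L,L/2)\le e^{-L/2}$ for large $L$, and (2.3) gives the last bound. $\square$

In particular, the lowest even and odd eigenvalues are simple within their subspaces. By reflection symmetry, both eigenvectors have momentum zero.

## 6. Sheared tori

Put $T_0=\lambda^{1/2}$ and $\widetilde H_L=H_L^--fL$.

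**Lemma 8.** If $T_0\le r\le1/g$, $h\ge r^{13}$ and $a\in\mathbb R$, then
$$\bigl|\operatorname{Tr}\bigl(\Theta e^{iaP}Q_re^{-h(H_r^+-E(r))}\bigr)\bigr|\le e^{-(M_0+3)r}.$$

*Proof.* Choose $s\in[16r^2\lambda,32r^2\lambda]$ so that $n=h/2s$ is an integer. On the circle of length $r$ we have $1-\theta(s)\le2g^4$, so $(1-\theta(s))M_0r\le1$. By Proposition 7, $|E(r)|\le2r$, and Lemma 6 applies with $\rho=\frac12$ and $Q=Q_r$. Since $\lambda\le r^2$, Lemmas 5 and 6 bound the trace by $C2^{-n}\exp(-M_0r+Cr^7)$. Finally, $n\ge r^9/64$. $\square$

Call $(L,T)$ *admissible* if $T\ge T_0$, $L\le T^{200}$, and either
$$\text{(I)}\quad T^{30}\le L\le1/g\qquad\text{or}\qquad\text{(II)}\quad L\ge g^{-5}T.$$
For $\ell\ge T_0$, put $L(\ell)=(8\ell)^{30}$ if this is at most $1/g$, and $L(\ell)=(8\ell)^{151}$ otherwise. Then $(L(\ell),T)$ is admissible for every $T\in[\ell,8\ell]$.

**Proposition 9.**

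(a) If $(L,T)$ is admissible, $|a|\le L$ and $r_a=\sqrt{T^2+a^2}$, then
$$\operatorname{Tr}e^{-T\widetilde H_L+iaP}=\frac{LT}{r_a}\Delta(r_a)\bigl(1+O(Le^{-\gamma T})\bigr)+O(e^{-(M_0+3)T}).$$

(b) If $T_0\le T\le2\lambda^2$ and $L=T^{30}$, then $\Delta(T)=\dfrac{2Y(L,T)}{LZ(L,T)}\bigl(1+O(Le^{-\gamma T})\bigr)$.

(c) For all $T\ge T_0$, $\Delta(T)\le e^{-3M_0T/4}$.

*Proof.* Call a quantity *negligible* if it is $O(e^{-(M_0+3)T})$. The trace in (a) is $\widetilde Z=e^{fLT}Z(\Gamma,\chi)$, where $\Gamma$ has basis $(L,0),(a,T)$ and $\chi$ takes the values $-1,+1$ on it.

Let $\nu_1$ be a shortest nonzero vector of $\Gamma$. Put $r=|\nu_1|\ge T$ and $h=LT/r\le L$. Hermite's bound $r^2\le2LT/\sqrt3$ gives $h\ge r/2$ and $h\ge\frac12\sqrt{LT}$. Thus $h\ge T^{15}$ under (I), and $h\ge2M_0T$ under (II). We apply (2.1) in a rotated frame.

*Case 1: $\chi(\nu_1)=-1$.* Taking $\nu_1$ as the spatial circle gives $\widetilde Z\le e^{frh}Y(r,h)$. This is negligible, by (4.3) under (I) and by Proposition 7 under (II).

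*Case 2: $\chi(\nu_1)=1$, (I) holds, and $h<r^{13}$.* Let $\nu_2$ be a shortest vector not parallel to $\nu_1$. Then $\nu_1,\nu_2$ is a basis, so $\chi(\nu_2)=-1$. Also $|\nu_2|\le\min(L,2h)$. Put $h_2=LT/|\nu_2|$, so that $h_2\ge r/2\ge\frac12T^{15/13}$. By (4.3), $\widetilde Z\le e^{fLT}Y(|\nu_2|,h_2)$ is negligible.

*Case 3: all other cases.* Here $\widetilde Z=e^{frh}\operatorname{Tr}(\Theta e^{-hH_r^++ia'P})$ for some $a'$. The range of $Q_r$ contributes negligibly, by Lemma 8 under (I) and by Proposition 7 under (II). The two lowest states contribute $e^{-h(E(r)-fr)}(1-e^{-h\Delta(r)})$. Hence
$$\widetilde Z=h\Delta(r)\bigl(1+O(Le^{-\gamma T})\bigr)+O(e^{-(M_0+3)T}).\tag{6.1}$$

If $r_a\le2T$, every lattice vector not parallel to $(a,T)$ has length at least $L/2$. Then $\nu_1=\pm(a,T)$, we are in Case 3, and (6.1) is (a). In particular (a) holds for $a=0$.

For (b), combine the case $a=0$ with $e^{fLT}Z(L,T)=2+O(Le^{-\gamma T})$, which follows from Proposition 7. The additive error is absorbed using Proposition 4(b).

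For (c), suppose that $\Delta(T)\le e^{-mT}$ with $m\le M_0$. Let $L=L(T)$. The case $a=0$ at $T$ and at $2T$, together with $Y(L,2T)\le Y(L,T)^2$, gives
$$\Delta(2T)\le20Le^{-2mT}.$$
So doubling $T$ lowers the rate $m$ by $O(T^{-1}\log T)$, and these losses are summable. By (b) and Proposition 4(b), we may start with $m=0.9M_0$ on $[T_0,2T_0]$. This proves (c).

It remains to prove (a) when $r_a>2T$. The main term is negligible by (c), so we must show that $\widetilde Z$ is negligible in Case 3. Write $\nu_1=m(L,0)+n(a,T)$. Here $m$ is even because $\chi(\nu_1)=1$, and $n$ is odd because $\nu_1$ is primitive. If $|n|=1$, then $r\ge r_a$, since $|a|\le L$. Otherwise $r\ge3T$. In both cases $r>2T$, and (6.1) is negligible by (c). $\square$

## 7. The two masses

For $p\in\mathbb R$ define
$$\kappa_p(T)=\int_{\mathbb R}\frac T{2r_a}\Delta(r_a)\cos(pa)\,da.\tag{7.1}$$
Let $\operatorname{Tr}_p$ be the trace over $\{P=p\}$, for $p\in\frac\pi L\mathbb Z$. Multiply Proposition 9(a) by $e^{-ipa}/2L$ and integrate over $[-L,L]$. Using Proposition 9(c) for the tail, we get, for admissible $(L,T)$,
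$$\operatorname{Tr}_pe^{-T\widetilde H_L}=\kappa_p(T)+O\bigl(Le^{-\gamma T}\kappa_0(T)+e^{-(M_0+3)T}\bigr).\tag{7.2}$$
The main term does not depend on $L$. This lets us pass spectral information from one volume to the next.

**Proposition 10.** There are numbers $M,M^*,\tau_*$ satisfying, as $g\to0$,
$$M=M_0+\mu_0+o(1),\qquad M^*=M+\sqrt3+o(1),\qquad\tau_*=M+\beta+o(1),$$
such that the following holds. With $\Omega_0(p)=\sqrt{M^2+p^2}$ and $\Omega_1(p)=\sqrt{M^{*2}+p^2}$, for all $T\ge T_0$ and $p\in\mathbb R$,
$$\bigl|\kappa_p(T)-e^{-T\Omega_0(p)}-e^{-T\Omega_1(p)}\bigr|\le C(1+|p|T)e^{-\tau_*T}.$$

*Proof.* Let $\mathcal P(\ell;m_0,m_1,\tau)$ be the statement
$$|\kappa_0(T)-e^{-m_0T}-e^{-m_1T}|\le e^{-\tau T}\qquad(\ell\le T\le4\ell).$$

**Initial scale.** Let $T\in[T_0,4T_0]$. In (7.1), use Propositions 9(b) and 4(b) where $r_a\le2T$, and Proposition 9(c) elsewhere. For $m=M_0+O(1)$, Laplace's method gives
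$$\int_{\mathbb R}\frac T{2r_a}\sqrt{\frac{2M_0}{\pi r_a}}\,e^{-mr_a}\,da=e^{-mT}\bigl(1+O(g^2)\bigr).$$
Since $g\le e^{-\gamma T}$ in this range, $\mathcal P(T_0;m_0,m_1,\tau)$ holds with
$$m_0=M_0+\mu_0,\qquad m_1=m_0+\sqrt3,\qquad\tau=m_0+\beta.\tag{7.3}$$

**Induction.** Assume $\mathcal P(\ell;m_0,m_1,\tau)$, with $\ell\ge T_0$ and with parameters within $(\gamma-\beta)/10$ of (7.3). Let $m_0'\le m_1'\le\cdots$ be the eigenvalues of $\widetilde H_{L(\ell)}$ on $\{P=0\}$. Put
$$x_i=e^{\ell(\tau-m_i')},\qquad y_j=e^{\ell(\tau-m_j)}.$$
Then $y_1\ge e^{\ell/10}$ and $y_1^4\le y_0$. By (7.2), $\sum x_i^t=y_0^t+y_1^t+O(1)$ for $t=1,2,4$. Lemma 3(b) gives $\sum_{i\ge2}x_i=O(1)$ and
$$\ell|m_j'-m_j|\le Ce^{-2\ell(\tau-m_j)}\qquad(j=0,1).\tag{7.4}$$
Hence, for $T\in[2\ell,8\ell]$,
$$\operatorname{Tr}_0e^{-T\widetilde H_{L(\ell)}}=e^{-m_0'T}+e^{-m_1'T}+O(e^{-\tau T}).$$
By (7.2) the same formula holds for $\kappa_0(T)$. This proves $\mathcal P(2\ell;m_0',m_1',\tau-C/\ell)$.

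Along the scales $\ell=2^nT_0$, the total change in the parameters is $O(1/T_0)=o(1)$. So the induction continues indefinitely, and the parameters converge to limits $M,M^*,\tau_*$.

The right side of (7.4) decreases at least geometrically from one scale to the next. So (7.4) also holds with $m_j'$ replaced by its limit. For $T\in[\ell,2\ell]$, replacing $m_j$ by its limit therefore changes $e^{-m_jT}$ by $O(e^{-\tau T})$. As $\tau\ge\tau_*$, this proves the proposition for $p=0$.

**Nonzero momentum.** We use the identity
$$\kappa_p(T)=\kappa_0(T)-pT\int_0^\infty\frac{\kappa_0(\sqrt{T^2+b^2})}{\sqrt{T^2+b^2}}\,J_1(pb)\,db.\tag{7.5}$$
To prove it, insert (7.1), pass to polar coordinates in $(a,b)$, and use
$$\int_0^\pi J_1(z\sin\vartheta)\,d\vartheta=\frac{2(1-\cos z)}z.$$
The proof applies with any exponentially decaying function in place of $\Delta$. By (2.2), the function $\frac{2m}\pi K_1(mr)$ has transform (7.1) equal to $e^{-T\sqrt{m^2+p^2}}$. Subtract these functions for $m=M$ and $m=M^*$ from $\Delta$, and apply (7.5) with $|J_1|\le1$. $\square$

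## 8. Proof of Theorem 1

Let $\ell\ge T_0$, $L=L(\ell)$, $T\in[\ell,8\ell]$ and $p_*=8(L/g)^3$. By (7.2) and Proposition 10,
$$\operatorname{Tr}_pe^{-T\widetilde H_L}=e^{-T\Omega_0(p)}+e^{-T\Omega_1(p)}+O\bigl((L/g)^4e^{-\tau_*T}\bigr)\qquad(|p|\le p_*).\tag{8.1}$$
Since $H_0\ge|P|$, (2.4) gives
$$\widetilde H_L\ge\tfrac14H_0+\tfrac12(L/g)^3\qquad\text{on }\{|P|>p_*\}.\tag{8.2}$$

**Proof of (A).** Fix $g$ so small that $M+2-\varepsilon<\tau_*<M+2$, and choose $\tau'\in(M+2-\varepsilon,\tau_*)$. Every large $L$ equals $L(\ell)$ with $\ell=L^{1/151}/8$. For $|p|>p_*$, the assertions follow from (8.2).

Let $|p|\le p_*$. For large $L$, the error in (8.1) is at most $e^{-\tau'T}$. Let $\widetilde{\mathcal E}_i$ be the eigenvalues of $\widetilde H_L$ on $\{P=p\}$, and put
$$x_i=e^{\ell(\tau'-\widetilde{\mathcal E}_i)},\qquad y_j=e^{\ell(\tau'-\Omega_j(p))}.$$
If $y_1>1$, then $0<\tau'-\Omega_1\le0.3$, while
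$$\Omega_1-\Omega_0=\frac{M^{*2}-M^2}{\Omega_0+\Omega_1}\ge1.7.$$
So $y_1^4\le y_0$ in that case, and Lemma 3(b) applies for every $p$. It gives $x_2=O(1)$ and $\max(x_j,1)\asymp\max(y_j,1)$ for $j=0,1$. That is,
$$\widetilde{\mathcal E}_2\ge\tau'-C/\ell,\qquad\bigl|\widetilde{\mathcal E}_j\wedge\tau'-\Omega_j(p)\wedge\tau'\bigr|\le C/\ell\quad(j=0,1).$$
Since $E(L)-fL\to0$, this proves (A). The case $p=0$ shows that $M$ and $M^*$ do not depend on $\varepsilon,\beta,\gamma$.

**Proof of (C).** Let $T=\ell\ge\lambda^2$. Sum (8.1) over $p$, and use (8.2) for the remaining momenta. This gives
$$\operatorname{Tr}e^{-T\widetilde H_L}=\sum_{p\in\frac\pi L\mathbb Z}e^{-T\Omega_0(p)}+O\bigl((L/g)^9e^{-M^*T}\bigr).$$
By Poisson summation and (2.2), the sum equals $L\frac{2M}\pi K_1(MT)(1+O(e^{-L}))$. Also $(L/g)^9\le e^{T/10}$ and $M^*-M\ge1.7$. Comparison with Proposition 9(a) at $a=0$ gives
$$\Delta(T)=\frac{2M}\pi K_1(MT)\bigl(1+O(e^{-T})\bigr).$$

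**Proof of (B).** Proposition 10 gives $M^*-M\to\sqrt3$, and shows that $\mu:=M-M_0$ is bounded.

Fix $n$. For small $g_1$ put
$$T=\log^2(4/g_1),\qquad L=T^{30},\qquad N=g_1^{-300-20n},$$
and let $g$ range over $[g_1/4,g_1]$. Write $K_1(z)=\sqrt{\pi/2z}\,e^{-z}\mathsf k(z)$, where $\mathsf k(z)\sim1+\frac3{8z}+\cdots$ has an asymptotic expansion in $1/z$. Compare (C) with Propositions 9(b) and 4(c). Since $e^{-T}=O(g^\infty)$, we get
$$\mu=\mu_0+\frac1T\Bigl[\tfrac12\log\bigl(1+\tfrac34g^2\mu\bigr)+\log\mathsf k(MT)-\log\Bigl(1+\sum_{j=1}^nb_jg^{2j}\Bigr)\Bigr]+O(g^{2n+1}).$$
Here $1/M=\frac34g^2/(1+\frac34g^2\mu)$, so $\mu$ enters the right side only through $g^2\mu$. Repeated substitution gives
$$\mu(g)=\mu_0+\sum_{j=1}^n\mu_j(g_1)\,g^{2j}+O(g^{2n+1})\qquad(g_1/4\le g\le g_1),$$
with coefficients that depend on $g_1$ but not on $g$.

The polynomials for $g_1$ and $g_1/2$ agree to within $O(g_1^{2n+1})$ on $[g_1/4,g_1/2]$. After rescaling this interval, equivalence of norms on polynomials of bounded degree gives
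$$\mu_j(g_1)-\mu_j(g_1/2)=O(g_1^{2n+1-2j}).$$
So along $g_1=2^{-i}$ the coefficients converge to limits $\mu_j$, with the same error bound. Therefore
$$\mu(g)=\mu_0+\sum_{j=1}^n\mu_jg^{2j}+O(g^{2n+1}).$$
By uniqueness of asymptotic coefficients, the $\mu_j$ do not depend on $n$. Applying the result with $n+1$ improves the remainder to $O(g^{2n+2})$. $\square$
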